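# Thompson's group V is not quasi-isometric to F or T

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Thompson's group $V$ does not coarsely embed in Thompson's groups $F$ or $T$, so it is quasi-isometric to neither. In contrast, $T$ embeds quasi-isometrically in $F$. The starting point is the theorem of Burillo, Cleary, Stein and Taback that the number of carets estimates word length in $T$. The same methods show that the optimal $L^1$ compression function of $V$ is $r/\log r$. They also lower the best upper bound on the Dehn function of $V$ from $n^6$ to $n^2(\log n)^{2+o(1)}$.

## 1. Introduction

A basic question about Thompson's groups $F<T<V$ is whether their large-scale geometry tells them apart. Are any two of them quasi-isometric? Which of them embed coarsely in which?

### Previous results

Let $N(g)$ be the number of carets in either tree of the reduced tree pair diagram of $g$. Word length is comparable to $N$ in $F$, by Burillo [4] and Burillo–Cleary–Stein [5], and in $T$, by Burillo–Cleary–Stein–Taback [6]. In $V$, Birget [2] showed that word length lies between constant multiples of $N$ and $N\log N$, and that the upper bound is attained. It follows that the inclusions $F\to T\to V$ are quasi-isometric embeddings.

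Birget's theorem concerns one particular function on $V$ and does not by itself give a quasi-isometry invariant. The familiar invariants do not separate the three groups. All three have type $F_\infty$ [3], exponential growth, infinite asymptotic dimension and linear divergence [9]. Amenability cannot separate $T$ from $V$, and by a recent preprint [17] $F$ is nonamenable too. To my knowledge, no two of the groups were known to be non-quasi-isometric, and it was not known whether $V$ coarsely embeds in $T$, or $T$ in $F$.

The Dehn functions of $F$ and $T$ are quadratic, by Guba [11] and Migliorini [16]. That of $V$ is conjectured to be quadratic (see [16, 18]). Guba [10] bounded it by $n^{11}$, and the best previous bound is Lorrain's $n^6$ [15].

### New results

Following [1], a map between finitely generated groups is *regular* if it is Lipschitz and its fibres have uniformly bounded size. Coarse embeddings, quasi-isometric embeddings and inclusions of finitely generated subgroups are regular. So are compositions of regular maps.

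**Theorem A.** *There is no regular map from $V$ to $F$ or to $T$. In particular, $V$ is not quasi-isometric to $F$ or $T$. More generally, there is no regular map from $V$ to any finitely generated group that embeds quasi-isometrically in an $L^1$ space.*

The same conclusions follow for every finitely generated group containing $V$, such as the Brin–Thompson groups $nV$.

**Theorem B.** *There is a quasi-isometric embedding of $T$ in $F$.*

Theorems A and B determine all embedding relations among the three groups, whether quasi-isometric, coarse or regular. The groups $F$ and $T$ embed in each other and in $V$, and $V$ embeds in neither.

The next theorem shows that Birget's logarithm is intrinsic to the geometry of $V$.

**Theorem C.** *Let $f\colon V\to L^1$ be Lipschitz. Suppose that $\|f(g)-f(h)\|\ge\rho(d(g,h))$ for all $g,h$, where $\rho\colon[0,\infty)\to[0,\infty)$ is nondecreasing. Then $\rho(r)=O(r/\log r)$. This order of growth is attained.*

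The upper bound is the new part. That it is attained follows from [2] and Farley's construction [8].

**Theorem D.** *The Dehn function of $V$ satisfies*
$$\delta_V(n)=O\big(n^2(\log n)^2(\log\log n)^3\big).$$

The exponent of $n$ is optimal, because $V$ contains $\mathbb Z^2$ and so is not hyperbolic.

Two questions remain open. We do not decide whether $F$ and $T$ are quasi-isometric, and Theorem D falls short of the quadratic conjecture by its logarithmic factors.

### The idea

The caret estimate of [6] implies that $T$ embeds quasi-isometrically in $\ell^1$. We show that $V$ contains finite subgroups that are incompatible with such an embedding.

Arrange the leaves of a tree in $k\approx\log m$ rows of length $m$. In $V$, one permutation can be applied to any set of rows simultaneously by a word of length $O(m\log m)$. These elements form an expanding generating set of $\mathrm{Sym}(m)^k$. Hence a Lipschitz map to $L^1$ keeps the average distance in this subgroup at $O(m\log m)$. By counting, a regular map to a finitely generated group makes the average distance at least of order $m(\log m)^2$.

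The use of expansion to obstruct embeddings in $L^1$ goes back to Linial, London and Rabinovich [14]. Apart from standard facts about Thompson's groups [7], the only result used without proof is Theorem 2.1.

## 2. Carets and $\ell^1$

Each group carries a fixed finite generating set and the word metric $d(g,h)=|g^{-1}h|$. The letters $c,C$ denote positive constants that may change from line to line.

Let $\mathfrak C=\{0,1\}^{\mathbb N}$. A finite binary word $w$ defines a *cone* $w\mathfrak C$. A map is *rigid* on $w\mathfrak C$ if there it has the form $w\omega\mapsto w'\omega$ for some word $w'$. The group $V$ consists of the bijections of $\mathfrak C$ that are rigid on each cone of some finite partition into cones. Its subgroups $F$ and $T$ consist of the elements preserving the lexicographic order and the associated cyclic order, respectively. All three are finitely presented.

Finite partitions into cones are the leaf sets of finite rooted binary trees. We identify the carets of a tree with its internal vertices. For $g\in V$, put
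$$\operatorname{Car}(g)=\{w: g\text{ is not rigid on }w\mathfrak C\}.$$
This finite, prefix-closed set is the set of carets of the source tree in the reduced diagram of $g$. Thus $N(g)=|\operatorname{Car}(g)|=N(g^{-1})$. Every diagram for $g$ is an expansion of the reduced one. For each $K$, only finitely many $g$ have $N(g)\le K$.

**Theorem 2.1** ([5] for $F$; [6, Theorem 5.1] for $T$). *For $G=F$ or $T$ there is a constant $C$ such that*
$$C^{-1}N(g)\le |g|_G\le CN(g)\qquad\text{for all }g\in G.$$

We now recall a construction of Farley [8]; see also Hughes [12]. For a word $w$, let $e_w\colon\mathfrak C\to\mathfrak C$ be the map $\omega\mapsto w\omega$, and let $Z$ be the set of all $e_w$. The group $V$ acts by composition on the countable set $VZ$.

We have $ge_w\in Z$ exactly when $g$ is rigid on $w\mathfrak C$. Therefore
$$Z\setminus g^{-1}Z=\{e_w:w\in\operatorname{Car}(g)\}.\tag{1}$$
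Define $\Phi\colon V\to\ell^1(VZ)$ by $\Phi(g)=1_{gZ}-1_Z$. By (1),
$$\|\Phi(g)-\Phi(h)\|_1=|gZ\,\triangle\, hZ|=2N(g^{-1}h).\tag{2}$$
In particular $N$ is subadditive, so $N(g)\le C|g|_V$ and $\Phi$ is Lipschitz. Theorem 2.1 and (2) give the following.

**Corollary 2.2.** *The groups $F$ and $T$ embed quasi-isometrically in $\ell^1$.*

## 3. Short words in V

For a finite set $X$, an *$X$-tree* is a rooted ordered binary tree whose leaves are labelled bijectively by $X$. Given $X$-trees $s,t$, let $[s,t]\in V$ be the element that, for each $x\in X$, maps the cone labelled $x$ in $t$ rigidly onto the cone labelled $x$ in $s$. Then $[s,t][t,u]=[s,u]$. Put
$$d(s,t)=\big|[s,t]\big|_V.$$
For a fixed $t_0$, the map $t\mapsto[t_0,t]$ into $V$ preserves distances.

Write $(a,b)$ for the tree with left subtree $a$ and right subtree $b$. An *$X$-forest* is an unordered set of labelled trees, its *components*, whose label sets partition $X$. A *move* replaces two components $a,b$ by $(a,b)$, or does the reverse.

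**Lemma 3.1.** *For each $K$ there is $C_K$ with the following property. If two $X$-trees $s,t$ are joined by $\ell$ moves through forests with at most $K$ components, then $d(s,t)\le C_K\ell$.*

*Proof.* Turn each forest in the sequence into an $X$-tree by joining its components in any way. Two consecutive trees are obtained by hanging the same $r\le K$ labelled trees on the leaves of two binary trees with $r$ leaves. So they differ by an element with $N\le K-1$. There are only finitely many such elements. ∎

A *bracketing* of labelled trees $a_1,\dots,a_r$, called its *items*, is a tree obtained by hanging them in this order on the leaves of a binary tree. The *list* of these items is the bracketing
$$\langle a_1,\dots,a_r\rangle=(a_1,(a_2,(\dots,a_r))).$$
A list with one item is that item, and an empty list is no tree at all. Removing the first item of a list, or adding a new first item, takes at most one move. This holds however large the items are, and items may themselves be lists.

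Every procedure below holds at most an absolute constant number of components at any time. Its *cost* is its number of moves, so Lemma 3.1 converts cost into a bound on word length. The moves may be chosen with full knowledge of the input. Any procedure can be run backwards at the same cost.

**Lemma 3.2.** *The following bounds hold independently of the sizes of the items.*

*(a) Reversing a list of $r$ items costs $O(r)$. So does separating it into two prescribed complementary sublists, or concatenating two lists with $r$ items in total.*

*(b) Turning a bracketing of $a_1,\dots,a_r$ into $\langle a_1,\dots,a_r\rangle$ costs $O(r)$.*

*(c) Any rearrangement of a list of $r\ge2$ items costs $O(r\log r)$.*

*(d) Turning the list of rows of a $k\times m$ array of items into the list of its columns costs $O(km)$. Here each row and each column is a list.*

*Proof.* (a) Transferring the items one at a time to an empty list reverses them. To separate, transfer each item to the appropriate one of two new lists, then reverse both. To concatenate, reverse the first list and transfer its items onto the second.

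(b) Keep a work list, whose only item is initially the given bracketing, and an output list. Remove the first item of the work list. If it is one of the $a_i$, add it to the output. Otherwise split it as $(b,b')$, and add $b'$ and then $b$ to the work list. After $2r-1$ rounds the work list is empty. Reverse the output.

(c) Use radix sort. Number the items in binary by their destinations $0,\dots,r-1$. For each digit, starting from the least significant, separate the list according to that digit and concatenate the sublists with the zeros first. There are $\lceil\log_2r\rceil$ passes, each of cost $O(r)$.

(d) Reverse the list of rows, so that they can be removed in the order $k,\dots,1$. Regard row $k$ as a list of $m$ partial columns with one item each. For $i=k-1,\dots,1$, take out row $i$ and repeat the following step $m$ times: remove the first partial column and the first remaining entry of row $i$, add the entry to the column, and add the column to an output list. Then reverse the output to obtain the new list of partial columns. Each row costs $O(m)$. ∎

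Applying (b) and (c) to a reduced diagram recovers Birget's bound:
$$|g|_V\le C\,N(g)\log(N(g)+1).\tag{3}$$

## 4. Expanding subgroups: proofs of Theorems A and C

Let $m\ge2$ and $k\ge1$, and put $X=\{1,\dots,k\}\times\{1,\dots,m\}$. Let $R$ be the $X$-tree that is the list of the $k$ rows $\langle(i,1),\dots,(i,m)\rangle$.

The group $H=\mathrm{Sym}(m)^k$ acts on $X$ by $h(i,j)=(i,h_i(j))$. Letting it permute the leaf cones of $R$ rigidly identifies $H$ with a subgroup of $V$. Under this identification $h=[R,R_h]$, where $R_h$ is obtained from $R$ by replacing each label $x$ by $h(x)$.

For $\pi\in\mathrm{Sym}(m)$ and $I\subseteq\{1,\dots,k\}$, let $\pi_I\in H$ have coordinate $\pi$ at each $i\in I$ and the identity elsewhere.

**Lemma 4.1.** $\;|\pi_I|_V\le C(km+m\log m)$, *with $C$ independent of $k,m,\pi,I$.*

*Proof.* We may assume $I\neq\emptyset$. Transform $R$ into $R_{\pi_I}$ as follows.

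1. Separate the rows in $I$ from the other rows, at cost $O(k)$.
2. Turn the list of rows in $I$ into a list of $m$ columns, at cost $O(km)$.
3. Rearrange the columns according to $\pi$. Each column is a single item, so this costs $O(m\log m)$.
4. Turn the columns back into rows, and interleave these with the other rows in the original order, at cost $O(km)$.

The costs are those of Lemma 3.2. Now apply Lemma 3.1. ∎

The next lemma says that the elements $\pi_I$ form an expanding generating set. Its proof combines the usual martingale decomposition with the bounded-product argument familiar from estimates of Kazhdan constants, as in [13].

**Lemma 4.2.** *Choose $x,y\in H$, $\pi\in\mathrm{Sym}(m)$ and $I\subseteq\{1,\dots,k\}$ uniformly and independently. Every map $f$ from $H$ to an $L^1$ space satisfies*
$$\mathbb E\,\|f(x)-f(y)\|_1\le4\,\mathbb E\,\|f(x)-f(x\pi_I)\|_1.$$

*Proof.* We first prove that every real-valued $f$ satisfies
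$$\mathbb E\,|f(x)-f(y)|^2\le4\,\mathbb E\,|f(x)-f(x\pi_I)|^2.\tag{4}$$

Work in $L^2(H)$ with the uniform probability measure, and let $(U_hf)(x)=f(xh)$. This is an orthogonal representation of $H$. The operator $P_i=\mathbb E_\pi U_{\pi_{\{i\}}}$ is the orthogonal projection that averages over the $i$th coordinate. It commutes with every $U_h$, because the $i$th factor is normal in $H$.

The projections $P_1\cdots P_{i-1}(1-P_i)$, for $1\le i\le k$, are mutually orthogonal and commute with every $U_h$. Their sum is $1-P_1\cdots P_k$, the projection onto the functions of mean zero. Put $f_i=P_1\cdots P_{i-1}(1-P_i)f$. Then
$$\mathbb E\,|f(x)-f(y)|^2=2\sum_i\|f_i\|^2,\qquad \|f-U_hf\|^2=\sum_i\|f_i-U_hf_i\|^2.\tag{5}$$

Since $P_if_i=0$, we have
$$\mathbb E_\pi\|f_i-U_{\pi_{\{i\}}}f_i\|^2=2\|f_i\|^2-2\langle f_i,P_if_i\rangle=2\|f_i\|^2.$$
For every $I$ we have $\pi_{I\cup\{i\}}=\pi_{I\setminus\{i\}}\pi_{\{i\}}$. Hence
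$$
\begin{aligned}
\|f_i-U_{\pi_{\{i\}}}f_i\|^2&=\|U_{\pi_{I\setminus\{i\}}}f_i-U_{\pi_{I\cup\{i\}}}f_i\|^2\\
&\le2\|f_i-U_{\pi_{I\setminus\{i\}}}f_i\|^2+2\|f_i-U_{\pi_{I\cup\{i\}}}f_i\|^2.
\end{aligned}
$$
If $I$ is uniform, then a fair random choice between $I\setminus\{i\}$ and $I\cup\{i\}$ is again uniform. Averaging over $\pi$ and $I$ therefore gives
$$2\|f_i\|^2\le4\,\mathbb E_{\pi,I}\|f_i-U_{\pi_I}f_i\|^2.$$
Summing over $i$ and using (5) proves (4).

For real $a,b$ we have $|a-b|=\int_{\mathbb R}|1_{a>\tau}-1_{b>\tau}|^2\,d\tau$. Applying (4) to the functions $1_{f>\tau}$ and integrating over $\tau$ proves the lemma for real-valued $f$. For $f$ with values in $L^1(\mu)$, apply the real-valued case pointwise and integrate against $\mu$. ∎

Now take $k=\lceil\log m\rceil$ and call the resulting subgroup $H_m$. Since $d(x,x\pi_I)=|\pi_I|_V$, Lemmas 4.1 and 4.2 give the following.

**Proposition 4.3.** *For every Lipschitz map $f\colon V\to L^1$ there is a constant $C$ such that, for all $m\ge2$,*
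$$\mathbb E_{x,y\in H_m}\|f(x)-f(y)\|_1\le C\,m\log m.$$

Counting gives a larger lower bound.

**Lemma 4.4.** *Let $\Gamma$ be a finitely generated group, and let $\varphi\colon V\to\Gamma$ have fibres of size at most $D$. There is $c>0$ such that, for all large $m$, at least half of the pairs $(x,y)\in H_m^2$ satisfy*
$$d_\Gamma(\varphi(x),\varphi(y))\ge c\,m(\log m)^2.$$

*Proof.* Choose $A>1$ so that every ball of radius $r\ge 0$ in $\Gamma$ has at most $A^r$ elements. For each $x$, at most $DA^r$ elements $y$ satisfy $d_\Gamma(\varphi(x),\varphi(y))\le r$. On the other hand, for large $m$,
$$\log|H_m|=\lceil\log m\rceil\log m!\ge\tfrac12m(\log m)^2.$$
Take $r=m(\log m)^2/(4\log A)$. Then $DA^r\le|H_m|/2$ for large $m$. ∎

**Proof of Theorem A.** Suppose that $\varphi\colon V\to\Gamma$ is regular and that $\Psi\colon\Gamma\to L^1$ is a quasi-isometric embedding. The map $\Psi$ is Lipschitz, since distinct elements of $\Gamma$ are at distance at least $1$. So $f=\Psi\circ\varphi$ is Lipschitz. Lemma 4.4 gives
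$$\mathbb E_{x,y\in H_m}\|f(x)-f(y)\|_1\ge c\,m(\log m)^2-C$$
for all large $m$. This contradicts Proposition 4.3. By Corollary 2.2, the argument applies to $\Gamma=F$ and $\Gamma=T$. ∎

**Proof of Theorem C.** Apply Lemma 4.4 to the identity map of $V$, and put $r_m=c\,m(\log m)^2$ with the resulting constant $c$. Together with Proposition 4.3, this gives $\rho(r_m)\le Cm\log m$ for large $m$.

Given a large $r$, take the least $m$ with $r_m\ge r$. Then $r_m\le2r$ and $\log r\le2\log m$, so
$$\rho(r)\le\rho(r_m)\le C\frac{r_m}{\log m}\le 4C\frac r{\log r}.$$

Conversely, (3) and the bound $N(g)\le C|g|_V$ give $N(g)\ge c|g|_V/\log(|g|_V+1)$ for $g\ne1$. By (2), the Lipschitz map $\Phi$ attains the order $r/\log r$. ∎

## 5. Embedding T in F: proof of Theorem B

We lift an element of $T$ to the line and restrict it to an interval two periods long. Such an interval contains one intact copy of the tree diagram and only boundedly many more, so the caret count changes by a bounded factor.

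### Lifts

Order $\mathbb Z\times\mathfrak C$ lexicographically. Its cones are the sets $\{n\}\times w\mathfrak C$, and rigid maps between cones are defined as before.

Each $u\in T$ lifts to an order-preserving bijection of $\mathbb Z\times\mathfrak C$ of the form
$$(n,\omega)\mapsto(n+\varepsilon(\omega),u\omega),$$
where $\varepsilon$ is constant on each source leaf cone of the reduced diagram. Indeed, take $\varepsilon=0$ on the leaves preceding the one sent to the first target leaf, and $\varepsilon=1$ on the others. An order-preserving lift is unique up to adding an integer to $\varepsilon$.

For $\eta\in\mathfrak C$, let $\tilde u_\eta$ be the lift taking $(0,\eta)$ to $(0,u\eta)$. By uniqueness,
$$\widetilde{(vu)}_\eta=\tilde v_{u\eta}\,\tilde u_\eta.\tag{6}$$

### Coordinates on two periods

Let $\Omega\subset\mathfrak C$ be the $T$-invariant set of sequences with infinitely many zeros and infinitely many ones. For $\eta\in\Omega$ and $j\ge1$, define two words:

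- $r_j(\eta)$ is obtained by cutting $\eta$ after its $j$th zero and changing that zero to a one;
- $l_j(\eta)$ is obtained by cutting $\eta$ after its $j$th one and changing that one to a zero.

Let $J_\eta$ be the open interval between $(-1,\eta)$ and $(1,\eta)$. It is the disjoint union, in increasing order, of the cones
$$\dots,\ \{-1\}\times r_2(\eta)\mathfrak C,\ \ \{-1\}\times r_1(\eta)\mathfrak C,\ \ \{0\}\times\mathfrak C,\ \ \{1\}\times l_1(\eta)\mathfrak C,\ \ \{1\}\times l_2(\eta)\mathfrak C,\ \dots$$
Similarly, $\mathfrak C^\circ=\mathfrak C\setminus\{0^\infty,1^\infty\}$ is the disjoint union, in increasing order, of
$$\dots,\ 0^31\mathfrak C,\ \ 0^21\mathfrak C,\ \ 01\mathfrak C,\ \ 10\mathfrak C,\ \ 1^20\mathfrak C,\ \dots$$
Define an order-preserving bijection $\sigma_\eta\colon\mathfrak C^\circ\to J_\eta$ by
$$0^{j+1}1\omega\mapsto(-1,r_j(\eta)\omega),\qquad01\omega\mapsto(0,\omega),\qquad1^j0\omega\mapsto(1,l_j(\eta)\omega)\qquad(j\ge1).$$
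Every cone contained in $\mathfrak C^\circ$ or in $J_\eta$ lies in one of the listed cones. So $\sigma_\eta$ and $\sigma_\eta^{-1}$ are rigid on every cone in their domains.

The lift $\tilde u_\eta$ maps $J_\eta$ onto $J_{u\eta}$. Put
$$\kappa(u,\eta)=\sigma_{u\eta}^{-1}\,\tilde u_\eta\,\sigma_\eta,$$
and extend this to an order-preserving bijection of $\mathfrak C$ by fixing $0^\infty$ and $1^\infty$. By (6),
$$\kappa(vu,\eta)=\kappa(v,u\eta)\,\kappa(u,\eta).\tag{7}$$

**Lemma 5.1.** *For all $u\in T$ and $\eta\in\Omega$, we have $\kappa(u,\eta)\in F$ and*
$$N(u)\le N(\kappa(u,\eta))\le2N(u)+2.$$

*Proof.* Write $\kappa=\kappa(u,\eta)$. In the reduced diagram of $u$, let $a$ be the source leaf with $\eta=a\zeta$, and let $b$ be its image. Then $u\eta=b\zeta$, and $\tilde u_\eta(n,a\omega)=(n,b\omega)$ for all $n$ and $\omega$.

The interval $J_\eta$ contains exactly $2N(u)+1$ cones of the form $\{n\}\times a'\mathfrak C$ with $a'$ a source leaf. All $N(u)+1$ leaves occur with $n=0$, and each leaf other than $a$ occurs once more, with $n=1$ or $n=-1$. The lift $\tilde u_\eta$ is rigid on each of these cones. So their preimages under $\sigma_\eta$ are cones on which $\kappa$ is rigid.

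The rest of $J_\eta$ consists of the two end pieces
$$\{(-1,a\omega):\omega>\zeta\}\qquad\text{and}\qquad\{(1,a\omega):\omega<\zeta\}.$$
Suppose that $a$ contains $p$ zeros and $b$ contains $q$ zeros. For $j\ge1$ we have
$$r_{p+j}(\eta)=a\,r_j(\zeta),\qquad r_{q+j}(u\eta)=b\,r_j(\zeta).$$
Thus the first end piece has preimage $0^{p+2}\mathfrak C\setminus\{0^\infty\}$, and $\kappa(0^{p+j+1}1\omega)=0^{q+j+1}1\omega$ for all $j\ge1$. So $\kappa$ maps $0^{p+2}\mathfrak C$ rigidly onto $0^{q+2}\mathfrak C$. The same argument with the words $l_j$ handles the other end.

Hence $\kappa$ is rigid on each cone of a partition into $2N(u)+3$ cones. This proves that $\kappa\in F$ and gives the upper bound.

If $\kappa$ is rigid on $01w\mathfrak C$, then $\tilde u_\eta=\sigma_{u\eta}\kappa\sigma_\eta^{-1}$ is rigid on $\{0\}\times w\mathfrak C$, so $u$ is rigid on $w\mathfrak C$. Therefore $w\mapsto01w$ injects $\operatorname{Car}(u)$ into $\operatorname{Car}(\kappa)$. This gives the lower bound. ∎

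**Proof of Theorem B.** Fix $\xi\in\Omega$ and define $\Theta\colon T\to F$ by $\Theta(g)=\kappa(g,g^{-1}\xi)$. Apply (7) with $v=g$, $u=g^{-1}h$ and $\eta=h^{-1}\xi$. This gives
$$\Theta(g)^{-1}\Theta(h)=\kappa(g^{-1}h,h^{-1}\xi).$$
By Lemma 5.1,
$$N(g^{-1}h)\le N\big(\Theta(g)^{-1}\Theta(h)\big)\le2N(g^{-1}h)+2.$$
Theorem 2.1, applied to both $T$ and $F$, shows that $\Theta$ is a quasi-isometric embedding. ∎

## 6. The Dehn function: proof of Theorem D

Fix a finite presentation of $V$. Let $\delta(n)$ be the largest area of a loop of length at most $n$ in the Cayley graph.

**Proposition 6.1.** *There is a constant $C$ such that, for all $n\ge2$,*
$$\delta(n)\le Cn^2\,\delta(\lceil C\log n\rceil).$$

*Proof.* We contract a loop through forests with arbitrarily many components, as one does in the Stein–Farley cube complex. We then store each forest in a single tree, using a compressed binary trie.

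Let $1=g_0,g_1,\dots,g_\nu=1$ be the vertices of a loop of length $\nu\le n$.

**Step 1: one set of leaves for the whole loop.** For each $i$,
$$Z\setminus g_iZ\subseteq\bigcup_{j=1}^{\nu}(g_{j-1}Z\setminus g_jZ).$$
The right side is independent of $i$, and it has $O(n)$ elements by (2). By (1), the prefix-closed set $\bigcup_i\operatorname{Car}(g_i^{-1})$ therefore has $O(n)$ elements. Let $t_0$ be the tree with this set of carets. Let $X$ be its set of leaves, each labelled by itself, so that $|X|=O(n)$.

Every $g_i^{-1}$ is rigid on every leaf cone of $t_0$. Thus $g_i=[t_0,t_i]$ for an $X$-tree $t_i$, and $t_\nu=t_0$.

The element $[t_{i-1},t_i]$ is a generator or the inverse of one, and this pair of trees is an expansion of its reduced diagram. So $t_{i-1}$ and $t_i$ are bracketings of the same boundedly many items, possibly in different orders. They are therefore joined by boundedly many moves.

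We obtain a closed sequence of $X$-forests $f_0,\dots,f_\ell=f_0$ with $\ell=O(n)$. Consecutive terms differ by a move, and the sequence visits $\{t_0\},\dots,\{t_\nu\}$ in order, with bounded gaps.

**Step 2: a grid of forests.** For a forest $f$, let $D(f)$ be the set of labelled subtrees rooted at its carets. Each such subtree includes all descendants of its root. We use three immediate facts.

- The set $D(f)$ determines the $X$-forest $f$.
- A subset of $D(f)$ that is closed under passing to subtrees in $D(f)$ equals $D(f')$ for a forest $f'$ obtained from $f$ by splitting.
- Two forests $f,f'$ differ by a move exactly when $|D(f)\,\triangle\, D(f')|=1$.

The union of the sets $D(f_i)$ has $M\le|X|+\ell=O(n)$ elements. List them as $u_1,\dots,u_M$ in nondecreasing order of number of leaves. For $0\le i\le\ell$ and $0\le j\le M$, define the forest $f_{i,j}$ by
$$D(f_{i,j})=D(f_i)\cap\{u_1,\dots,u_j\}.$$
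Horizontal or vertical neighbours in this grid are equal or differ by a move. Moreover $f_{i,M}=f_i$ and $f_{0,j}=f_{\ell,j}$, and every $f_{i,0}$ is the forest of single leaves.

**Step 3: storing a forest in a tree.** Choose $b=O(\log n)$ with $b\ge1$ and $2^b\ge|X|$. Give the elements of $X$ distinct addresses in $\{0,1\}^b$. The address of a labelled tree is the address of the label of its leftmost leaf.

Given an $X$-forest $f$, hang each component at its address in the complete binary tree of depth $b$. Delete the branches that carry no component, and suppress the vertices with only one child. Call the resulting $X$-tree $S(f)$. Note that $S(\{t\})=t$.

We claim that if $f$ and $f'$ differ by a move, then
$$d(S(f),S(f'))=O(\log n).\tag{8}$$
Suppose that $f'$ is obtained by replacing components $A,B$ by $(A,B)$. The new component has the address of $A$.

In the complete binary tree, at most $2b$ branches hang off the two paths from the root to the addresses of $A$ and $B$. Each nonempty one yields the same subtree in $S(f)$ as in $S(f')$. So $S(f)$ and $S(f')$ are bracketings of the same at most $2b+2$ items, namely these subtrees together with $A$ and $B$. The two orders of the items differ only in the position of $B$.

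Turn $S(f)$ into a list, separate $B$ from the other items, reinsert it in its new position, and form the bracketing $S(f')$. By Lemma 3.2(a,b) this costs $O(b)$. Lemma 3.1 now gives (8).

**Step 4: filling the loop.** Put $v_{i,j}=[t_0,S(f_{i,j})]\in V$. Join neighbouring grid points by geodesics, making the same choices for $i=0$ and $i=\ell$. By (8), each of the $\ell M$ quadrilaterals has perimeter $O(\log n)$. The row $j=0$ is constant. Hence the loop formed by the row $j=M$ has area at most $\ell M\,\delta(\lceil C\log n\rceil)$.

That loop passes through $g_0,\dots,g_\nu$ in order, and its segment from $g_{i-1}$ to $g_i$ has length $O(\log n)$. Replacing these segments by the original edges requires at most $n$ further loops of length $O(\log n)$. Since $\ell M+n=O(n^2)$, the proposition follows. ∎

**Proof of Theorem D.** Fix $C$ as in Proposition 6.1 and put $K(n)=\lceil C\log n\rceil$. Choose $n_0\ge2$ so that $K(n)<n$ and $CK(n)^3\le n$ for all $n\ge n_0$. Choose $A$ so that $\delta(n)\le An^3$ for $1\le n<n_0$. By induction, for $n\ge n_0$,
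$$\delta(n)\le Cn^2\cdot AK(n)^3\le An^3.$$
Substituting this cubic bound into Proposition 6.1 gives $\delta(n)=O(n^2(\log n)^3)$. Substituting once more gives
$$\delta(n)=O\big(n^2(\log n)^2(\log\log n)^3\big).\qquad∎$$
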